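\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\Tk}{{\mathcal T}}
\newcommand{\Sk}{{\mathcal S}}
\newcommand{\Dk}{{\mathcal D}}
\newcommand{\Ek}{{\mathcal E}}
\newcommand{\Hk}{{\mathcal H}}
\newcommand{\Pk}{{\mathcal P}}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
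\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Singular spectrum of self-affine tilings]{Self-affine tilings, Galois conjugates, and singularity of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The discrete spectrum of a self-affine tiling system is governed by the Galois conjugates of the eigenvalues of the expansion map $\phi$. We prove that these numbers also constrain the absolutely continuous spectrum. If $\phi$ is diagonalizable and there is an absolutely continuous component, then the substitution matrix has an eigenvalue whose modulus is $|\det\phi|^{1/2}$ times a product of numbers $\max(|\eta|,|\eta|^{-1})$, with each $\eta$ conjugate to an eigenvalue of $\phi$. If there is no such eigenvalue, all spectral measures are carried by a set of less than full Hausdorff dimension. Consequently, a primitive substitution with irreducible characteristic polynomial has purely singular spectrum if its matrix is not unimodular, if its expansion factor is totally real or Salem, or if it is non-Pisot and has at most five letters. The proof rests on a rigidity theorem for matrix cocycles over toral endomorphisms, which need not be hyperbolic.
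\end{abstract}


\thanks{2020 {\em Mathematics Subject Classification:} Primary 37B52; Secondary 37A30, 52C23
\\ \indent
{\em Key words and phrases}: self-affine tiling, substitution, singular spectrum, spectral cocycle, Salem number}

\maketitle

\section{Introduction}

\noindent
The translation action on the hull of a self-affine tiling of $\R^d$ preserves a unique probability measure, so it defines a unitary representation of $\R^d$. The spectrum of this representation has a discrete, a singular continuous and an absolutely continuous part. In a diffraction picture the first is seen as Bragg peaks and the last as a diffuse background.

The discrete part is controlled by arithmetic. Lee and Solomyak \cite{LS} considered diagonalizable expansion maps $\phi$ whose eigenvalues are algebraic conjugates of equal multiplicity. They proved that the system has a relatively dense set of eigenvalues when the spectrum of $\phi$ is a Pisot family, and is weakly mixing otherwise. This leaves open the type of the continuous spectrum, which in the non-Pisot case is the whole spectrum. The Thue--Morse and Rudin--Shapiro substitutions show that both continuous types occur. We ask for an algebraic condition that excludes the absolutely continuous one.

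For substitutions of constant length $q$ there is an answer. Building on the work of Queff\'elec \cite{Que} and Bartlett \cite{Bar}, Berlinkov and Solomyak \cite{BeS} showed that the spectrum is singular unless the substitution matrix has an eigenvalue of modulus $\sqrt q$. Outside constant length the main tool has been a matrix cocycle of trigonometric polynomials, called the Fourier or spectral cocycle. Its top Lyapunov exponent $\chi$ satisfies $\chi\le\frac12\log|\det\phi|$, and strict inequality implies singularity. This method is due to Baake, Frank, G\"ahler, Grimm, Ma\~nibo and Robinson \cite{BFGR,BGrM,BGaM}, who treat diffraction, and to Bufetov, Solomyak and Trevi\~no \cite{BS1,BS2,ST}, who treat the dynamical spectrum; see \cite{BGKMM} for a recent account. In these papers the strict inequality is verified for particular examples and families, by estimating $\chi$. As far as we know, no criterion in terms of eigenvalues has been available, even for all irreducible substitutions on two letters.

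We prove such a criterion for every self-affine tiling with a diagonalizable expansion map, in every dimension (Theorem~\ref{th-main}). It contains the theorem of Berlinkov and Solomyak. Its conclusion is stronger than singularity: one set of Hausdorff dimension less than $d$ carries all spectral measures.

For substitutions with irreducible characteristic polynomial the criterion holds in great generality (Theorem~\ref{th-subs}). It covers all those with determinant different from $\pm1$, all those on two letters, all those with a totally real or Salem expansion factor, and all non-Pisot ones on at most five letters. In these cases the alternative of Lee and Solomyak can be completed: if the Pisot condition fails, the self-similar tiling flow has purely singular continuous spectrum. We do not settle all irreducible substitutions; Remark~\ref{rem-limits} describes what is left.

\subsection{Structure of the proof.}
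The key result is Theorem~\ref{th-key}. It says that the equality $\chi=\frac12\log|\det\phi|$, which concerns almost every point of a torus, forces an exact relation between eigenvalues at every periodic point. In this respect it resembles the theorems of Liv\v{s}ic \cite{Liv}. However, our matrices need not be invertible, and the base map need not be hyperbolic.

If equality holds, we construct two measurable fields $g$ and $h$ of positive semidefinite matrices, invariant under the cocycle, with $\tr(gh)$ equal to a positive constant. They need not be continuous. But $g$ is analytic along the expanding directions and $h$ is analytic along the contracting ones. This is enough to describe a long passage near a fixed point by a compact operator, acting on a space like those introduced by Rugh \cite{Rugh}. The constancy of $\tr(gh)$ forces the operator to have an eigenvalue of modulus one, and its eigenvalues are explicit.

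Section~\ref{sec-main} deduces the main results from Theorem~\ref{th-key}. The key theorem is proved in Section~\ref{sec-key}, using a lemma from the Appendix.

\section{Definitions and statement of results}

\noindent
Our terminology follows \cite{LS}. Let $T_1,\ldots,T_\kappa$ be prototiles in $\R^d$, that is, labelled compact sets equal to the closures of their interiors. A {\em tile-substitution} $\om$ with expansion map $\phi$ is given by finite sets $\Dk_{ij}\subset\R^d$ such that
\[
\om(T_j)=\{t+T_i:\ t\in\Dk_{ij},\ 1\le i\le\kappa\}
\]
is a tiling of $\phi T_j$. One sets $\om(x+T_j)=\phi x+\om(T_j)$. The {\em substitution matrix} $M$ has entries $\#\Dk_{ij}$. A {\em self-affine tiling} is a repetitive tiling $\Tk$ of finite local complexity with $\om(\Tk)=\Tk$, where $M$ is primitive. Its hull $X_\Tk$ is the closure of its set of translates.

We use three known facts. The translation action on $X_\Tk$ has a unique invariant probability measure $\mu$ \cite{Sol,LMS}. Tile boundaries have Lebesgue measure zero \cite{Prag}, so
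\[
\lam:=|\det\phi|
\]
is the Perron--Frobenius eigenvalue of $M$. The eigenvalues of $\phi$ are algebraic integers \cite{KS}. Throughout the paper, {\em $\phi$ is assumed to be diagonalizable over $\C$}.

For a measure-preserving action of $\R^d$, let $U_x$ be the Koopman operators. The spectral measure $\sigma_f$ of $f\in L^2$ is defined by $\langle U_xf,f\rangle=\int e^{2\pi i x\cdot\xi}\,d\sigma_f(\xi)$.

\begin{defi}
The action has {\em thin spectrum} if there is a Borel set $E\subset\R^d$ with $\dim_H E<d$ such that $\sigma_f(\R^d\setminus E)=0$ for every $f\in L^2$. For a $\Z$-action we use the same definition, with $E\subset\R/\Z$ and $d=1$.
\end{defi}

A thin spectrum is purely singular. Let $\Sigma(\phi)\subset[1,\infty)$ be the set of all finite products, including the empty product, of the numbers
\[
\max(|\eta|,|\eta|^{-1}),\qquad \eta\ \mbox{a Galois conjugate of an eigenvalue of }\phi .
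\]
Repetitions are allowed. Only finitely many elements of $\Sigma(\phi)$ lie below any given bound, so the hypothesis of the next theorem is a finite list of inequalities.

\begin{theorem}\label{th-main}
Let $\Tk$ be a self-affine tiling of $\R^d$ with a diagonalizable expansion map $\phi$. Suppose that the substitution matrix has no eigenvalue $\theta$ with
\begin{equation}\label{eq-res}
|\theta|\in\sqrt\lam\cdot\Sigma(\phi).
\end{equation}
Then $(X_\Tk,\R^d,\mu)$ has thin spectrum. In particular, it has no absolutely continuous component.
\end{theorem}

\begin{remark}
Let $d=1$, and let $\lam$ be a rational integer, a quadratic unit or a Salem number. Then $\Sigma(\phi)$ consists of the powers of $\lam$. Since $|\theta|\le\lam$, condition \eqref{eq-res} says exactly that $|\theta|=\sqrt\lam$. For constant length this is the criterion of \cite{BeS}. The Rudin--Shapiro substitution, which has $\lam=2$ and the eigenvalue $\sqrt2$, shows that the hypothesis cannot be omitted.
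\end{remark}

Now let $\zeta$ be a primitive substitution on $\kappa\ge2$ letters, with matrix $M$ and Perron--Frobenius eigenvalue $\lam$. We call $\zeta$ {\em irreducible} if the characteristic polynomial of $M$ is irreducible over $\Q$. Assigning a positive length to each letter gives a suspension flow over the subshift of $\zeta$. The lengths given by a left Perron--Frobenius eigenvector are called {\em natural}; they give the self-similar tiling flow.

\begin{theorem}\label{th-subs}
Let $\zeta$ be a primitive irreducible substitution. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\lam$ is not an algebraic unit, that is, $\det M\neq\pm1$;
\item[(b)] every conjugate of $\lam$ is real or has modulus one;
\item[(c)] $\lam$ has degree four;
\item[(d)] $\lam$ is not a Pisot number, and either its degree is prime or the Galois group acts doubly transitively on its conjugates.
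\end{itemize}
Then the subshift of $\zeta$ has thin spectrum, and so does its suspension flow for every choice of positive lengths.

In particular, this is true for every irreducible substitution on two letters, and for every non-Pisot irreducible substitution on at most five letters.
\end{theorem}

Here is a consequence of Theorem~\ref{th-main} in the setting of \cite{LS}. Recall that a set of algebraic integers is a {\em Pisot family} if it contains all conjugates of its elements that have modulus at least one.

\begin{cor}\label{cor-high}
Let $\Tk$ be as in the first sentence of Theorem~\ref{th-main}. Suppose that all eigenvalues of $\phi$ have the same minimal polynomial $P$, and that the characteristic polynomial of $M$ is irreducible. Assume that either
\begin{itemize}
\item[(a)] $d$ is odd and $|P(0)|>1$, or
\item[(b)] the roots of $P$ are multiplicatively independent and $\phi$ has a real eigenvalue of odd multiplicity.
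\end{itemize}
Then the spectrum is thin. If, in addition, the eigenvalues of $\phi$ have equal multiplicities and do not form a Pisot family, then the spectrum on the orthogonal complement of the constants is purely singular continuous.
\end{cor}

Theorem~\ref{th-main} is the first of a sequence of tests. Let $\Gamma\subset\R^d$ be the smallest additive group that contains all the sets $\Dk_{ij}$ and satisfies $\phi\Gamma\subset\Gamma$. It is finitely generated, because $\phi$ is annihilated by a monic integer polynomial. Put
\[
V=\operatorname{Hom}(\Gamma,\R),\qquad L=\operatorname{Hom}(\Gamma,\Z),\qquad \TT=V/L,
\]
and write $\langle t,x\rangle$ for the value of $x\in V$ at $t\in\Gamma$. The rule $\langle t,Ax\rangle=\langle\phi t,x\rangle$ defines a linear map $A$ of $V$ and an endomorphism of the torus $\TT$. The {\em Fourier matrix} and its cocycle are
\[
B(x)_{ij}=\sum_{t\in\Dk_{ij}}e^{2\pi i\langle t,x\rangle},\qquad B_n(x)=B(x)B(Ax)\cdots B(A^{n-1}x).
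\]
Thus $B(0)=M$. Finite matrices will carry the Hilbert--Schmidt norm, and integrals over $\TT$ are taken with respect to Haar probability measure. The Lyapunov exponent is
\[
\chi=\inf_{n\ge1}\frac1n\int_\TT\log\|B_n\|.
\]

\begin{theorem}\label{th-per}
For a self-affine tiling with a diagonalizable expansion map, the following are equivalent:\\
{\bf (i)} $\chi<\frac12\log\lam$.\\
{\bf (ii)} For some $n\ge1$ and $x\in\TT$ with $A^nx=x$, the spectral radius of $B_n(x)$ is less than $\lam^{n/2}$.\\
{\bf (iii)} For some $n\ge1$ and $x\in\TT$ with $A^nx=x$, no eigenvalue $\gamma$ of $B_n(x)$ satisfies $|\gamma|^{1/n}\in\sqrt\lam\cdot\Sigma(\phi)$.\\
If they hold, then $(X_\Tk,\R^d,\mu)$ has thin spectrum.
\end{theorem}

Theorem~\ref{th-main} is the case $n=1$, $x=0$. Periodic points of $A$ have finite order in $\TT$. Hence, whenever (i) is true, it can be certified by an exact computation with one matrix over a cyclotomic field.

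\begin{remark}\label{rem-limits}
The test at $x=0$ has limits. It gives nothing when $\sqrt\lam\in\Sigma(\phi)$, since $\theta=\lam$ then satisfies \eqref{eq-res}. This happens for self-similar tilings of the plane, for which one has to use another periodic point in Theorem~\ref{th-per}.

Two classes of irreducible substitutions are not fully covered by Theorem~\ref{th-subs}. The first consists of the Pisot units outside (b) and (c), for which the Pisot substitution conjecture asserts more. The second consists of the non-Pisot units of composite degree at least six that satisfy the relation \eqref{eq-alpha} below. We make no claim about either class.
\end{remark}

\section{Preliminaries}

\noindent
Since $\phi$ is diagonalizable, it is annihilated by the product of the distinct minimal polynomials of its eigenvalues. The same polynomial annihilates $A$. Therefore $A$ is diagonalizable over $\C$, and each of its eigenvalues is conjugate to an eigenvalue of $\phi$. In particular, no eigenvalue of $A$ is zero or a root of unity. There may be eigenvalues of modulus one.

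Let $\Dk^n_{ij}$ be the set of $t$ such that $t+T_i\in\om^n(T_j)$. By induction,
\[
B_n(x)_{ij}=\sum_{t\in\Dk^n_{ij}}e^{2\pi i\langle t,x\rangle}.
\]
The elements of $\Dk_{ij}^n$ define distinct characters of $\TT$, and there are $(M^n)_{ij}$ of them. Parseval's identity and the Perron--Frobenius theorem give
\begin{equation}\label{eq-parseval}
\int_\TT\|B_n\|^2=\sum_{i,j}(M^n)_{ij}\le K\lam^n .
\end{equation}
Here and below, $K$ denotes positive constants that do not depend on $n$. By Jensen's inequality, \eqref{eq-parseval} gives the known bound $\chi\le\frac12\log\lam$.

The next theorem describes the case of equality. It does not refer to tilings.

\begin{theorem}\label{th-key}
Let $A$ be an endomorphism of a torus $\TT=V/L$ that is diagonalizable over $\C$ and has no eigenvalue equal to zero or to a root of unity. Let $\eta_1,\ldots,\eta_p$ be its eigenvalues of modulus greater than one, and $\nu_1,\ldots,\nu_q$ those of modulus less than one, listed with multiplicity. Let $C$ be a $\kappa\times\kappa$ matrix of trigonometric polynomials on $\TT$, and put $C_n(x)=C(x)C(Ax)\cdots C(A^{n-1}x)$. Suppose that
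\begin{equation}\label{eq-hyp}
\sup_{n\ge1}\int_\TT\|C_n\|^2<\infty\qquad\mbox{and}\qquad\int_\TT\log\|C_n\|\ge0\quad\mbox{for all }n\ge1 .
\end{equation}
Then $C(0)$ has an eigenvalue $\gamma$ such that
\[
|\gamma\,\eta^{-a}\nu^{b}|=1\quad\mbox{for some }a\in\N_0^p,\ b\in\N_0^q .
\]
\end{theorem}

We use multi-index notation, and $\N_0=\{0,1,2,\ldots\}$. The proof is in Section~\ref{sec-key}.

\section{Proof of the main theorems}\label{sec-main}

\noindent
In this section $C_n=\lam^{-n/2}B_n$. Suppose that $\chi<\frac12\log\lam$. Then $\int\log\|C_m\|<0$ for some $m$, and so $\int\log(\|C_m\|+\eps)<0$ for small $\eps>0$. Approximating this continuous function uniformly, we find a real trigonometric polynomial $\psi$ and $\delta>0$ such that
\begin{equation}\label{eq-psi}
\log\|C_m\|\le\psi\quad\mbox{on }\TT,\qquad\int_\TT\psi=-3\delta .
\end{equation}

\begin{prop}\label{prop-equiv}
Conditions {\rm (i)}, {\rm (ii)} and {\rm (iii)} of Theorem~\ref{th-per} are equivalent.
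\end{prop}

\begin{proof}
(i) $\Rightarrow$ (ii). Take a prime $\ell$ that does not divide $\det A$ and is so large that no nonzero frequency of $\psi$ lies in $\ell\Gamma$. The mean of $\psi$ over the finite group $\{x\in\TT:\ell x=0\}$ is then $-3\delta$. The map $A^m$ permutes this group, so the sum of $\psi$ along one of its cycles is negative. If the cycle has length $r$ and contains $x$, then $A^{mr}x=x$ and $\|C_{mr}(x)\|<1$.

(ii) $\Rightarrow$ (iii) holds because $\Sigma(\phi)\subset[1,\infty)$.

(iii) $\Rightarrow$ (i). Suppose that (i) fails, and let $A^nx_0=x_0$. Consider the matrix $x\mapsto C_n(x_0+x)$ over the endomorphism $A^n$. Its $k$-th product is $C_{nk}(x_0+x)$. Hence it satisfies \eqref{eq-hyp}, by \eqref{eq-parseval} and the definition of $\chi$. Theorem~\ref{th-key} gives an eigenvalue $\gamma$ of $B_n(x_0)$ with $|\gamma|=\lam^{n/2}|\eta^a\nu^{-b}|^n$, where the $\eta_i$ and $\nu_j$ are eigenvalues of $A$. Since $|\eta^a\nu^{-b}|\in\Sigma(\phi)$, condition (iii) fails.
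\end{proof}

That (i) implies singularity is known in various forms \cite{BGaM,BS1,BS2,ST}. We give a proof which also yields the bound on the dimension, and which allows the lengths to be changed. Let $\varrho:\Gamma\to\R^d$ be a homomorphism with the following property:
\begin{equation}\label{eq-lac}
\begin{array}{c}
\mbox{for each $t\in\Gamma\setminus\{0\}$ there is $r\ge1$ such that}\\[2pt]
|\varrho(\phi^{j+r}t)|\ge3\,|\varrho(\phi^jt)|>0\quad\mbox{for all large }j .
\end{array}
\end{equation}
The inclusion of $\Gamma$ in $\R^d$ has this property, since $\phi$ is expanding. Define $\iota:\R^d\to V$ by $\langle t,\iota\xi\rangle=\varrho(t)\cdot\xi$. With $m,\psi,\delta$ as in \eqref{eq-psi}, put
\[
S_n(\xi)=\sum_{j=0}^{n-1}\psi(A^{mj}\iota\xi),\qquad E_n=\{\xi: S_n(\xi)>-\delta n\},\qquad E=\limsup_{n\to\infty}E_n .
\]

\begin{lemma}\label{lem-dim}
$\dim_HE<d$.
\end{lemma}

\begin{proof}
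We use the classical Riesz product estimate for lacunary sums. Fix a cube $Q\subset\R^d$. Choose an integrable function $F\ge0$ with $F\ge1$ on $Q$, whose Fourier transform is supported in a ball $\{|\tau|\le R\}$.

The function $\psi+3\delta$ is a finite linear combination of functions $\cos(2\pi\langle t,x\rangle+\vartheta)$ with $t\ne0$. Fix one of them, and put $\tau_j=\varrho(\phi^{mj}t)$ and $c_j(\xi)=\cos(2\pi\tau_j\cdot\xi+\vartheta)$. Discard finitely many indices $j$ and split the others into $r$ residue classes. By \eqref{eq-lac} we may assume that within each class $|\tau_j|>2R$ and $|\tau_j|$ increases by a factor of at least $3$ at each step.

Let $J$ be the set of indices $j<n$ in one class. Every nonempty sum of vectors $\pm\tau_j$ with distinct $j\in J$ has norm greater than $R$. Since $e^{ay}\le\cosh a+y\sinh a$ for $|y|\le1$ and $a\in\R$, we get
\[
\int_Q\exp\Bigl(a\sum_{j\in J}c_j\Bigr)\le\int F\prod_{j\in J}(\cosh a+c_j\sinh a)=(\cosh a)^{\#J}\int F\le Ke^{a^2n/2}.
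\]
Thus, for each $a>0$, the set where $|\sum_{j\in J}c_j|>an$ meets $Q$ in volume at most $Ke^{-a^2n/2}$. Taking $a$ small and summing over the classes and the frequencies, we obtain
\[
\vol\{\xi\in Q:S_n(\xi)>-2\delta n\}\le Ke^{-cn},
\]
where $c>0$ does not depend on $Q$.

The Lipschitz constant of $S_n$ is at most $K\Lambda^n$, for some $\Lambda>1$. For large $n$ we therefore have $S_n>-2\delta n$ on every grid cube of side $\Lambda^{-n}$ that meets $E_n$. It follows that a bounded part of $E_n$ is covered by $Ke^{-cn}\Lambda^{dn}$ such cubes. Hence $\dim_HE\le\max(0,\,d-c/\log\Lambda)$.
\end{proof}

\begin{lemma}\label{lem-carry}
Consider a probability-preserving action of $\R^d$, together with point sets $Y^l_j\subset\R^d$, for $l\ge0$ and $1\le j\le\kappa$, that depend measurably and equivariantly on the point of the space. Suppose that
\begin{equation}\label{eq-hier}
Y^l_i=\bigsqcup_{j}\ \bigsqcup_{t\in\Dk_{ij}}\bigl(Y_j^{l+1}+\varrho(\phi^lt)\bigr).
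\end{equation}
Suppose also that the sets $Y_j^l$ are uniformly discrete with a common constant, and that $Y_j^l$ has intensity $O(\lam^{-l})$. Then, for every bounded measurable function $w$ of compact support, the spectral measures of the functions
\[
f_j^l=\sum_{y\in Y_j^l}w(y)
\]
are carried by $E$.
\end{lemma}

\begin{proof}
The functions $f_j^l$ are uniformly bounded and have $L^1$-norm $O(\lam^{-l})$. Hence $\|f^l_j\|_2^2=O(\lam^{-l})$. Iterating \eqref{eq-hier} gives
\[
f_i^l=\sum_j\sum_{t\in\Dk^n_{ij}}U_{\varrho(\phi^lt)}f_j^{l+n}.
\]
In particular, it is enough to treat levels divisible by $m$. In the spectral representation, the last identity says that the vector $f^l$ is obtained from $f^{l+n}$ by multiplying by $B_n(A^l\iota\xi)$. For $\xi\notin E_{l+n}$ we have
\[
\|C_{mn}(A^{ml}\iota\xi)\|\le\exp\bigl(S_{l+n}(\xi)-S_l(\xi)\bigr)\le K_l\,e^{-\delta n}.
\]
Therefore
\[
\sum_i\sigma_{f_i^{ml}}(\R^d\setminus E_{l+n})\le K_l^2e^{-2\delta n}\lam^{mn}\sum_j\|f_j^{ml+mn}\|_2^2=O(e^{-2\delta n}).
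\]
So each set $\bigcap_{n\ge n_0}(\R^d\setminus E_n)$ is null for these measures, and the union of these sets is $\R^d\setminus E$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th-per} and~\ref{th-main}]
By Proposition~\ref{prop-equiv}, it remains to show that (i) implies thin spectrum. Let $\varrho$ be the inclusion.

The map $\om$ acts on $X_\Tk$, and it preserves $\mu$ by unique ergodicity. Let $\widehat X$ be its natural extension. This is the space of sequences $(\Sk_l)_{l\ge0}$ in $X_\Tk$ with $\om(\Sk_{l+1})=\Sk_l$, carrying the measure all of whose marginals are $\mu$. A vector $x$ acts by $\Sk_l\mapsto\Sk_l+\phi^{-l}x$, and $(\Sk_l)\mapsto\Sk_0$ is a factor map onto $X_\Tk$. The sets
\[
Y_j^l=\{\phi^ly:\ y+T_j\in\Sk_l\}
\]
satisfy the hypotheses of Lemma~\ref{lem-carry}.

Let $f$ be a bounded measurable function of $\Sk_0$ that depends only on the tiles meeting a fixed ball around the origin. Such functions are dense in $L^2(X_\Tk,\mu)$. Let $O_l$ be the event that the ball lies in the interior of a single tile of $\phi^l\Sk_l$. On $O_l$, the value of $f$ is determined by the type and the position of that tile. Hence $f\cdot1_{O_l}$ is a sum of $\kappa$ functions of the form considered in Lemma~\ref{lem-carry}. The probability of $O_l$ tends to one, because $\phi^{-l}$ shrinks the ball to a point and tile boundaries have measure zero. The functions with spectral measure carried by $E$ form a closed subspace, which therefore contains $L^2(X_\Tk,\mu)$. Lemma~\ref{lem-dim} completes the proof.
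\end{proof}

We turn to the arithmetic. If $\theta$ satisfies \eqref{eq-res}, then
\begin{equation}\label{eq-alpha}
\lam=\alpha\ov\alpha,\qquad\mbox{where}\quad\alpha=\theta\prod_{|\eta|>1}\eta^{-a_\eta}\prod_{|\eta|<1}\eta^{b_\eta}.
\end{equation}
Here $\eta$ runs over the conjugates of the eigenvalues of $\phi$, and $a_\eta,b_\eta\in\N_0$.

\begin{lemma}\label{lem-arith}
Let $\lam>1$ be a real algebraic integer that is larger than the moduli of its other conjugates, and suppose that it satisfies one of the conditions {\rm (a)--(d)} of Theorem~\ref{th-subs}. Then \eqref{eq-alpha} cannot hold with $\theta$ and all the $\eta$ conjugate to $\lam$.
\end{lemma}

\begin{proof}
Suppose that it holds. Then $\alpha$ belongs to the multiplicative group $G$ generated by the conjugates of $\lam$.

(a) All conjugates have the same norm from the splitting field to $\Q$. If $N$ is its absolute value, then \eqref{eq-alpha} gives $N=N^{2j}$ for an integer $j$. Hence $N=1$ and $\lam$ is a unit. This settles (a), and from now on we may assume that $\lam$ is a unit.

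(b) Remove from $\alpha$ the factors of modulus one. What remains is a real element $\alpha'\in G$ with $\lam=\alpha'^2$. Applying Galois automorphisms, we see that every generator of $G$ is a square in $G$. A finitely generated abelian group in which every element is a square is finite. This contradicts $\lam>1$.

(c) By (b), we may assume that the conjugates are $\lam$, a real number $\nu$, and a non-real pair $\eta,\ov\eta$. Then $\lam=\lam^{2i}\nu^{2j}|\eta|^{2k}$ with integers $i,j,k$. Since $\lam|\nu||\eta|^2=1$, we get
\[
\lam^{2i-1-k}\,|\nu|^{2j-k}=1 .
\]
The numbers $\lam$ and $\pm\nu$ have the same positive logarithmic Weil height, so the two exponents have the same absolute value. But they have different parity.

(d) The vectors $(n_\eta)$ with $\prod\eta^{n_\eta}=1$ span a Galois-invariant subspace of the rational permutation representation on the conjugates. That representation is the sum of the constant vectors and the vectors with sum zero. The second summand is irreducible over $\Q$ if the group is doubly transitive. It is also irreducible if the degree is prime, since the group then contains a cycle of that length. It is not contained in the span of the relations, because no $\lam/\eta$ with $\eta\neq\lam$ is a root of unity. So every relation has all its exponents equal.

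Apply this to $\alpha\ov\alpha/\lam=1$, and let $n$ be the common exponent. The exponent of $\lam$ is $1-2a_\lam$ if $\theta=\lam$, and $-1-2a_\lam$ otherwise. In particular $n\neq0$. If $n>0$, then $\theta=\lam$. As $\lam$ is not a Pisot number, it has a conjugate $\eta\ne\lam$ with $|\eta|\ge1$, and the exponent of this $\eta$ is at most zero. This is a contradiction. If $n<0$, take a conjugate with $|\eta|<1$, which exists because $\lam$ is a unit. Its exponent is at least zero, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-subs}]
Let $\ell_1,\ldots,\ell_\kappa$ be the natural lengths. They are rationally independent, by irreducibility. Put $T_j=[0,\ell_j]$ and $\phi=\lam$, and let $\Dk_{ij}$ be the set of left endpoints of the intervals of type $i$ in the subdivision of $\lam T_j$ prescribed by $\zeta$. Use the group $\Gamma=\bigoplus_j\Z\ell_j$, on which $\phi$ acts by the matrix $M$. The estimate \eqref{eq-parseval} holds as before, and the eigenvalues of both $A$ and $M$ are the conjugates of $\lam$. If $\chi\ge\frac12\log\lam$, then Theorem~\ref{th-key} applied to $\lam^{-1/2}B$ gives \eqref{eq-alpha}, contrary to Lemma~\ref{lem-arith}. So $\chi<\frac12\log\lam$.

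Given positive lengths $r_1,\ldots,r_\kappa$, define $\varrho(\ell_j)=r_j$. By the Perron--Frobenius theorem, $\lam^{-n}\varrho(\phi^nt)\to c\,t$ for every $t\in\Gamma$, where $c>0$ does not depend on $t$. This gives \eqref{eq-lac}.

The subshift is aperiodic, since its letter frequencies are irrational. By Moss\'e's recognizability theorem \cite{Mos}, each of its points has a unique decomposition into the words $\zeta^l(j)$ compatible with the subshift. In the suspension, let $Y_j^l$ be the set of left endpoints of the intervals occupied by these words. These sets satisfy the hypotheses of Lemma~\ref{lem-carry}. The intervals have lengths comparable to $\lam^l$, so the approximation argument used for Theorem~\ref{th-per} applies. Hence the flow has thin spectrum.

Finally, take all $r_j=1$ and regard a function $f$ on the subshift as a function on the suspension, constant on the fibres. The time-one map acts on it as the shift. Its spectral measure for the shift is therefore the image in $\R/\Z$ of its spectral measure for the flow, and this is carried by the image of $E$.

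For the last assertion, degree two is covered by (b), degree four by (c), and degrees three and five by (d).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-high}]
Up to sign, $\lam$ is a product of $d$ roots of $P$. Hence so is every eigenvalue $\theta$ of $M$, being a conjugate of $\lam$. If \eqref{eq-alpha} holds, then $\alpha=\pm\prod\eta^{w_\eta}$ with integer exponents, the product being over the roots of $P$. Let $m_\eta\ge0$ be the multiplicity of $\eta$ as an eigenvalue of $\phi$. Then
\[
\prod_\eta\eta^{n_\eta}=\pm1,\qquad n_\eta=w_\eta+w_{\ov\eta}-m_\eta .
\]
In case (a), taking norms gives $\sum n_\eta=0$, whereas $\sum n_\eta\equiv d\pmod 2$. In case (b) all $n_\eta$ vanish, whereas $n_\eta$ is odd for a real eigenvalue of odd multiplicity. So Theorem~\ref{th-main} applies. Under the additional hypothesis the system is weakly mixing, by the main theorem of \cite{LS}.
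\end{proof}

\section{Rigidity at a fixed point (proof of Theorem~\ref{th-key})}\label{sec-key}

\noindent
We assume that \eqref{eq-hyp} holds and that
\begin{equation}\label{eq-nores}
|\gamma\,\eta^{-a}\nu^b|\ne1\quad\mbox{for all eigenvalues $\gamma$ of $C(0)$ and all }a,b,
\end{equation}
and we derive a contradiction.

Write $V=V^u\oplus V^s\oplus V^c$, according to whether the eigenvalues of $A$ have modulus greater than, less than, or equal to one. On the complexifications of $V^u$ and $V^s$, choose coordinates $u_1,\ldots,u_p$ and $s_1,\ldots,s_q$ in which $A$ is diagonal. For $\eps>0$, let $D^u$ and $D^s$ be the open polydiscs of radius $\eps$ in these coordinates, and put $U=D^u\cap V^u$ and $S=D^s\cap V^s$. Then $A^{-1}U\subset U$ and $AS\subset S$.

Since $A$ is diagonalizable, it preserves a Euclidean norm on $V^c$. Let $\Omega$ be the closed ball of radius $\eps$ for this norm. The sets $U$, $S$ and $\Omega$ carry normalized Lebesgue measure, and $A$ preserves the measure on $\Omega$. If $V^s$ or $V^c$ is zero, the corresponding set is a single point.

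\medskip

We first describe the passage of an orbit near the origin. Let $\Hk$ be the Hardy space of holomorphic functions $D^s\to\C^\kappa$, in which the monomials $(s/\eps)^b$ times the standard basis vectors form an orthonormal basis. For $s\in D^s$, the evaluation $\ev_s:\Hk\to\C^\kappa$ is bounded. Let $(e_a)$ be the standard basis of $\ell^2=\ell^2(\N_0^p)$, and put
\[
\Ek=\ell^2\otimes\Hk,\qquad k_u=\sum_a(u/\eps)^ae_a\in\ell^2\quad(u\in D^u).
\]

We define commuting operators $X_1,\ldots,X_{p+q}$ of norm $\eps$ on $\Ek$. For $i\le p$, the operator $X_i$ acts on the first factor: it sends $e_a$ to $\eps e_{a-1_i}$ if $a_i>0$, and to zero otherwise. Here $1_i$ is the $i$-th unit multi-index. Thus $X_ik_u=u_ik_u$. The operator $X_{p+j}$ is multiplication by $s_j$ on the second factor. Define also
\[
\Delta(e_a\otimes f)=\eta^{-a}e_a\otimes(f\circ A).
\]

The matrix $C$ extends to an entire function on $V\otimes\C$. For $c\in\Omega$ we may therefore substitute the operators $X_i$ for the coordinates $(u,s)$ in $C(u+s+c)$. Call the result $C(X+c)$, and set
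\[
T(c)=C(X+c)\,\Delta,\qquad T_n(c)=T(c)T(Ac)\cdots T(A^{n-1}c).
\]
For $u\in D^u$ and $f\in\Hk$, the definitions give
\[
T(c)(k_u\otimes f)=k_{A^{-1}u}\otimes\bigl[s\mapsto C(A^{-1}u+s+c)f(As)\bigr].
\]
By induction,
\begin{equation}\label{eq-passage}
T_n(c)(k_u\otimes f)=k_{A^{-n}u}\otimes\bigl[s\mapsto C_n(A^{-n}u+s+c)f(A^ns)\bigr].
\end{equation}

In our orthonormal basis, the operator $T_*=C(0)\Delta$ does not depend on $\eps$. It is the direct sum of the matrices $\eta^{-a}\nu^bC(0)$, whose norms tend to zero. So $T_*$ is compact, and by \eqref{eq-nores} it has no spectrum on the unit circle. Moreover,
\[
\sup_{c\in\Omega}\|T(c)-T_*\|=O(\eps).
\]
We fix $\eps$ so small that the following lemma applies, with $R=A|_\Omega$.

\begin{lemma}\label{lem-dich}
Let $T_*$ be a compact operator on a separable Hilbert space $\Ek$, with no spectrum on the unit circle. There is $\eps_0>0$ with the following property.

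Let $R$ be a homeomorphism of a compact metric space $\Omega$ that preserves a Borel probability measure. Let $c\mapsto T(c)$ be a norm-continuous family of operators on $\Ek$ with $\|T(c)-T_*\|<\eps_0$, and put $T_n(c)=T(c)T(Rc)\cdots T(R^{n-1}c)$. Let $\alpha(c)$ be a measurable family of Hilbert--Schmidt operators from a separable Hilbert space into $\Ek$, and $\beta(c)$ a measurable family of bounded operators from $\Ek$ into a separable Hilbert space. If $\Phi$ is a constant such that
\[
\|\beta(c)\,T_n(c)\,\alpha(R^nc)\|_{HS}^2=\Phi\quad\mbox{for all $n\ge0$ and almost all }c,
\]
then $\Phi=0$.
\end{lemma}

The proof is in the Appendix. We shall use \eqref{eq-hyp} to construct such families with $\Phi>0$.

\medskip

Let $\Pk F(x)=|\det A|^{-1}\sum_{Ay=x}F(y)$ be the transfer operator of $A$ on $\TT$. It preserves integrals and satisfies $\Pk(F\cdot F'\circ A)=\Pk F\cdot F'$. Define positive semidefinite matrix functions
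\[
h_n=C_nC_n^*,\qquad g_n=\Pk^n(C_n^*C_n).
\]
By \eqref{eq-hyp}, both sequences are bounded in $L^1(\TT)$. The identity $C_{m+n}=C_m\cdot C_n\circ A^m$ gives
\begin{equation}\label{eq-rec}
h_{n+1}=C\,(h_n\circ A)\,C^*,\qquad g_{n+1}=\Pk(C^*g_nC),\qquad\tr(g_mh_n)=\Pk^m\|C_{m+n}\|^2 .
\end{equation}
On $V$ we have $g_n=W_n^*W_n$, where $W_n(x)$ is the column of blocks
\[
|\det A|^{-n/2}\,C_n\bigl(A^{-n}(x+v)\bigr),
\]
and $v$ runs over a set of representatives of $L/A^nL$. The function $W_n$ is entire.

\begin{lemma}\label{lem-band}
The integrals
\[
\int_{U\times\Omega}\ \sup_{s\in D^s}\|C_n(u+s+c)\|^2\,du\,dc,\qquad\int_{S\times\Omega}\ \sup_{u\in D^u}\|W_n(u+s+c)\|^2\,ds\,dc
\]
are bounded uniformly in $n$.
\end{lemma}

\begin{proof}
Every frequency $t$ of $C_n$ has the form $\langle t,x\rangle=\sum_{l<n}\langle t_l,A^lx\rangle$, where the $t_l$ belong to the finite set of frequencies of $C$. Summing geometric series, we get
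\[
|\langle t,y\rangle|\le K|y|\quad(y\in V^s),\qquad|\langle t,A^{-n}y\rangle|\le K|y|\quad(y\in V^u).
\]
By Parseval's identity and \eqref{eq-hyp}, it follows that
\[
\int_\TT\|C_n(x+iy)\|^2\,dx\le Ke^{K|y|}\qquad(y\in V^s).
\]
For $y\in V^u$ we have $\|W_n(\cdot+iy)\|^2=\Pk^n\|C_n(\cdot+iA^{-n}y)\|^2$, so in the same way
\[
\int_\TT\|W_n(x+iy)\|^2\,dx\le Ke^{K|y|}\qquad(y\in V^u).
\]

The mean value inequality for holomorphic functions gives a ball $S'\subset V^s$ such that
\[
\sup_{s\in D^s}\|C_n(u+s+c)\|^2\le K\int_{S'}\int_{S'}\|C_n(u+s+c+iy)\|^2\,ds\,dy .
\]
Integrate over $u$ and $c$. The point $u+s+c$ then ranges over a bounded subset of $V$, which is covered by finitely many fundamental domains of $L$. This proves the first bound. The second is obtained by exchanging the roles of $u$ and $s$.
\end{proof}

We record the Taylor coefficients of $C_n$ and $W_n$ in two families of positive operators. For $(u,c)\in U\times\Omega$, let $J_n:\C^\kappa\to\Hk$ send $z$ to the function $s\mapsto C_n(u+s+c)z$, and put $H_n(u,c)=J_nJ_n^*$. For $(s,c)\in S\times\Omega$, expand $W_n(u+s+c)=\sum_aW_{n,a}(u/\eps)^a$. Define an operator $Z_n$ on $\ell^2\otimes\C^\kappa$ by $Z_n(e_a\otimes z)=W_{n,a}z$, and put $G_n(s,c)=Z_n^*Z_n$. Then, for $u\in U$, $s\in S$, $c\in\Omega$ and $z\in\C^\kappa$,
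\begin{equation}\label{eq-gram}
\begin{split}
h_n(u+s+c)&=\ev_s\,H_n(u,c)\,\ev_s^*,\\
\langle g_n(u+s+c)z,z\rangle&=\langle G_n(s,c)(k_u\otimes z),\,k_u\otimes z\rangle .
\end{split}
\end{equation}
The traces of $H_n$ and $G_n$ are at most the two suprema in Lemma~\ref{lem-band}. Hence they are bounded in $L^1$.

\begin{prop}\label{prop-forms}
There are measurable positive semidefinite matrix functions $g,h$ on $\TT$, measurable families of positive trace class operators $G(s,c)$ and $H(u,c)$, and a constant $\Phi>0$, such that
\[
h=C\,(h\circ A)\,C^*\qquad\mbox{and}\qquad\tr(gh)=\Phi
\]
almost everywhere, and such that \eqref{eq-gram} holds almost everywhere with $g,h,G,H$ in place of $g_n,h_n,G_n,H_n$.
\end{prop}

\begin{proof}
We use the theorem of Koml\'os \cite{Kom}: a sequence bounded in $L^1$ of a probability space has a subsequence such that the arithmetic means of every further subsequence converge almost everywhere to a finite limit. By a diagonal argument, one subsequence serves countably many sequences at once.

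Apply this to the averages $N^{-1}\sum_{n=1}^N$ of the following functions: all matrix entries of $g_n$, $h_n$, $G_n$ and $H_n$, and the traces of $G_n$ and $H_n$. We obtain $N_1<N_2<\cdots$ such that the entries of
\[
h^{(r)}=\frac1r\sum_{i=1}^r\frac1{N_i}\sum_{n=1}^{N_i}h_n,
\]
and those of the similarly defined $g^{(r)}$, $G^{(r)}$ and $H^{(r)}$, converge almost everywhere, as do the traces. At almost every point the positive operators $G^{(r)}$ and $H^{(r)}$ thus have bounded traces and converge entrywise. So they converge in the weak operator topology to positive trace class operators $G$ and $H$. Let $g$ and $h$ be the limits of $g^{(r)}$ and $h^{(r)}$. The identities \eqref{eq-gram} are linear and weakly continuous, so they pass to the limit.

By \eqref{eq-rec}, the differences $C(h^{(r)}\circ A)C^*-h^{(r)}$ and $\Pk(C^*g^{(r)}C)-g^{(r)}$ telescope, and they tend to zero in $L^1$. Both operations preserve convergence almost everywhere. Hence
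\[
h=C\,(h\circ A)\,C^*,\qquad g=\Pk(C^*gC).
\]

Put $\Phi_r=\tr(g^{(r)}h^{(r)})$ and $\Phi=\tr(gh)=\lim\Phi_r$. By \eqref{eq-rec}, $\Phi_r$ is a convex combination of the functions $\Pk^m\|C_{m+n}\|^2$. From \eqref{eq-hyp} and the concavity of the logarithm we get
\[
\int\Phi_r\le K,\qquad\int\log\Phi_r\ge0 .
\]
The first inequality shows that $\Phi\in L^1$, by Fatou's lemma. Together they give
\[
\int\log^-\Phi_r\le\int\log^+\Phi_r\le K,
\]
where $\log^\pm=\max(\pm\log,0)$. So $\log^-\Phi$ is integrable, again by Fatou's lemma, and $\Phi>0$ almost everywhere. Finally,
\[
\Pk\Phi=\Pk\tr\bigl(C^*gC\,(h\circ A)\bigr)=\tr\bigl(\Pk(C^*gC)\,h\bigr)=\Phi .
\]
Thus $\Phi(x)\,dx$ is a finite $A$-invariant measure. The endomorphism $A$ is ergodic, as it has no root of unity among its eigenvalues. Hence $\Phi$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-key}]
By Proposition~\ref{prop-forms}, for all $n\ge0$ and almost every $x$,
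\begin{equation}\label{eq-const}
\tr\bigl(g(x)\,C_n(x)\,h(A^nx)\,C_n(x)^*\bigr)=\Phi ,
\end{equation}
where $C_0=I$. For $(u,s,c)\in U\times S\times\Omega$, take
\[
x=A^{-n}u+s+c,\qquad\mbox{so that}\qquad A^nx=u+A^ns+A^nc .
\]
Both points depend on $(u,s,c)$ through invertible linear maps. By Fubini's theorem we can fix $u\in U$ and $s\in S$ such that, for all $n\ge0$ and almost every $c$, the identity \eqref{eq-const} holds, the formula \eqref{eq-gram} for $g$ holds at $x$, and the formula \eqref{eq-gram} for $h$ holds at $A^nx$. Define
\[
\alpha(c):\Hk\to\Ek,\qquad\alpha(c)f=k_u\otimes H(u,c)^{1/2}f,
\]
and
\[
\beta(c):\Ek\to\ell^2\otimes\C^\kappa,\qquad\beta(c)=G(s,c)^{1/2}\,(I\otimes\ev_s).
\]
Then $\alpha(c)$ is Hilbert--Schmidt and $\beta(c)$ is bounded. By \eqref{eq-passage},
\[
\beta(c)T_n(c)\alpha(A^nc)f=G(s,c)^{1/2}\Bigl(k_{A^{-n}u}\otimes C_n(x)\,\ev_{A^ns}H(u,A^nc)^{1/2}f\Bigr).
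\]
Take squared norms and sum over an orthonormal basis of $\Hk$. In view of \eqref{eq-gram} and \eqref{eq-const}, this gives
\[
\|\beta(c)T_n(c)\alpha(A^nc)\|_{HS}^2=\tr\bigl(g(x)\,C_n(x)\,h(A^nx)\,C_n(x)^*\bigr)=\Phi>0 .
\]
This contradicts Lemma~\ref{lem-dich}. Hence \eqref{eq-nores} is false, which is the assertion of the theorem.
\end{proof}

\section{Appendix}

\noindent
We prove Lemma~\ref{lem-dich}. The first step is the standard persistence of a hyperbolic splitting. We include it because our operators are not invertible.

\medskip

\noindent{\em Step 1: an invariant splitting.}
Let $\Ek=\Ek^+\oplus\Ek^-$ be the spectral decomposition of $T_*$ into the parts outside and inside the unit circle. The space $\Ek^+$ is finite-dimensional. Choose equivalent norms in which $(T_*|_{\Ek^+})^{-1}$ and $T_*|_{\Ek^-}$ have norm less than one. Write $T(c)$ in blocks $T^{++}$, $T^{+-}$, $T^{-+}$, $T^{--}$, where the first sign indicates the target. Consider the equations
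\begin{align*}
Q^+(c)&=\bigl(T^{-+}+T^{--}Q^+(Rc)\bigr)\bigl(T^{++}+T^{+-}Q^+(Rc)\bigr)^{-1},\\
Q^-(Rc)&=(T^{++})^{-1}\Bigl(Q^-(c)\bigl(T^{-+}Q^-(Rc)+T^{--}\bigr)-T^{+-}\Bigr)
\end{align*}
for continuous families $Q^+(c):\Ek^+\to\Ek^-$ and $Q^-(c):\Ek^-\to\Ek^+$, with all blocks evaluated at $c$. If $\eps_0$ is small, each right-hand side defines a contraction of the unit ball in the supremum norm, and the fixed points have norm $O(\eps_0)$.

Their graphs give a continuous splitting $\Ek=\Ek^+(c)\oplus\Ek^-(c)$. The operator $T(c)$ maps $\Ek^+(Rc)$ bijectively onto $\Ek^+(c)$, and maps $\Ek^-(Rc)$ into $\Ek^-(c)$. For some $\rho<1$,
\begin{equation}\label{eq-dich}
\begin{split}
\|T_n(c)z\|&\ge K^{-1}\rho^{-n}\|z\|\qquad(z\in\Ek^+(R^nc)),\\
\|T_n(c)z\|&\le K\rho^n\|z\|\qquad\qquad(z\in\Ek^-(R^nc)).
\end{split}
\end{equation}
Decompose $\alpha(c)=\alpha^+(c)+\alpha^-(c)$ accordingly. Then
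\begin{equation}\label{eq-minus}
\|\beta(c)T_n(c)\alpha^-(R^nc)\|_{HS}\le K\rho^n\,\|\beta(c)\|\,\|\alpha(R^nc)\|_{HS}.
\end{equation}
Together with the hypothesis, this gives a finite measurable function $F$ such that
\begin{equation}\label{eq-plus}
\|\beta(c)T_n(c)\alpha^+(R^nc)\|\le F(c)\,F(R^nc)\qquad(n\ge0).
\end{equation}

\medskip

\noindent{\em Step 2: the expanding part contributes nothing.}
Define measurable families of subspaces $Z(c)\subset I(c)\subset\Ek^+(c)$ by
\begin{align*}
I(c)&=\sum_{j\ge0}\operatorname{ran}\bigl(T_j(c)\,\alpha^+(R^jc)\bigr),\\
Z(c)&=\bigl\{z\in I(c):\ \beta(R^{-i}c)\,T_i(R^{-i}c)\,z=0\ \mbox{ for all }i\ge0\bigr\}.
\end{align*}
The operator $T(c)$ maps $I(Rc)$ injectively into $I(c)$, and $Z(Rc)$ injectively into $Z(c)$. The dimensions are bounded and $R$ preserves the measure, so both maps are onto for almost every $c$. By \eqref{eq-dich},
\begin{equation}\label{eq-grow}
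\dist\bigl(T_n(c)z,Z(c)\bigr)\ge K^{-1}\rho^{-n}\dist\bigl(z,Z(R^nc)\bigr)\qquad(z\in I(R^nc)).
\end{equation}

Since $I(c)$ is finite-dimensional, finitely many indices suffice in both definitions. So there is a finite measurable function $F_1(c)$ with two properties. First, every unit vector of $I(c)$ can be written as
\[
\sum_{j\le F_1(c)}T_j(c)\,\alpha^+(R^jc)\,y_j\qquad\mbox{with}\quad\sum_j\|y_j\|\le F_1(c).
\]
Second, for all $z\in I(c)$,
\[
\dist(z,Z(c))\le F_1(c)\sum_{i\le F_1(c)}\|\beta(R^{-i}c)\,T_i(R^{-i}c)\,z\|.
\]

Let $z$ be a unit vector in $I(R^nc)$. Apply the first property at $R^nc$, the second at $c$, and \eqref{eq-plus} at the points $R^{-i}c$ with $i+n+j$ in place of $n$. We obtain
\[
\dist\bigl(T_n(c)z,Z(c)\bigr)\le F_2(c)\,F_2(R^nc),
\]
where $F_2(c)=F_1(c)\sum_{|i|\le F_1(c)}F(R^ic)$ is finite. By the Poincar\'e recurrence theorem, for almost every $c$ the right-hand side is bounded along an infinite sequence of $n$. If $I(c)\ne Z(c)$, then for each $n$ we can choose the unit vector $z\in I(R^nc)$ orthogonal to $Z(R^nc)$, and \eqref{eq-grow} gives a contradiction. Hence $I(c)=Z(c)$ almost everywhere. In particular,
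\[
\beta(c)\,T_n(c)\,\alpha^+(R^nc)=0\qquad\mbox{for all }n\ge0 .
\]

\medskip

\noindent{\em Step 3: conclusion.}
By Step 2 and \eqref{eq-minus},
\[
\Phi^{1/2}\le K\rho^n\,\|\beta(c)\|\,\|\alpha(R^nc)\|_{HS}
\]
for all $n$ and almost every $c$. By recurrence, the last factor is bounded along an infinite sequence of $n$. Therefore $\Phi=0$. \qed

\end{document}
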